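# On the critical exponent of the percolation function under hyperscaling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider Bernoulli bond percolation on $\mathbb Z^d$, with critical value $p_c$ and percolation function $\theta$. It is classical that $\theta$ grows at least linearly at $p_c$, so that the critical exponent $\beta$ is at most 1. We prove, in any dimension, that standard hyperscaling estimates at $p_c$ force $\theta(p)\ge c(p-p_c)^b$ with $b<1$. In particular $\theta''$ is then unbounded below near $p_c$.

For $d=3$ the required estimates are contained in a recent preprint of Guo, Li and Zeng. Combined with that work, our theorem gives $\beta<1$ on the cubic lattice, the three-dimensional counterpart of a planar theorem of Kesten and Zhang (1987). The main step is an estimate of Beurling type for critical clusters which does not use planarity.

## 1 Introduction

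The percolation function $\theta$ is the density of the infinite cluster. Away from the critical value it is very regular. For the Boolean model with bounded radii, Last, Penrose and Zuyev (2017) proved that it is infinitely differentiable there, and that it leaves zero at least linearly. They ended by asking how the second derivative behaves near the critical value.

This is a question about the exponent $\beta$ in the expected relation $\theta(p)\approx(p-p_c)^\beta$, since a bounded second derivative would give $\beta=1$. In this article we study it for Bernoulli bond percolation on $\mathbb Z^d$, the model for which the necessary critical estimates have become available.

The bound $\beta\le1$ is due to Chayes and Chayes (1986); see also Aizenman and Barsky (1987). Equality holds for $d\ge11$ (Barsky and Aizenman 1991; Hara and Slade 1990; Fitzner and van der Hofstad 2017). For $d=2$, Kesten and Zhang (1987) proved $\beta<1$ by planar arguments. For $d=3$, simulations give $\beta\approx0.42$ (Wang et al. 2013). Inequalities of Chayes and Chayes (1987) show that the exponents cannot all take their mean-field values when $d<6$, but they do not single out $\beta$.

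Much has recently been learned about the critical point itself. It is now known that $\theta(p_c)=0$ in all dimensions (Kozma and Nitzan 2024; Leder 2026; Wu and Yang 2026), and that the one-arm probability decays polynomially [OA]. For $d=3$, Guo, Li and Zeng (2026) obtain quasi-multiplicativity and hyperscaling up to constants. Such estimates are expected for all $d<6$; compare Borgs et al. (1999).

We show that they imply $\beta<1$, whatever the dimension (Theorem 3.1). In the classical proof of $\beta\le 1$, a path starting next to a finite cluster has to avoid that cluster, and this constraint is discarded. We show that the constraint costs a power of the scale, even at the most exposed points of the cluster (Theorem 3.4). Along the way we prove that the one-arm exponent is strictly smaller than $d/3$ (Proposition 4.2).

The implication is proved here in full. Its application to $\mathbb Z^3$ depends on the preprint of Guo, Li and Zeng, whose proof uses an annulus estimate from a companion paper listed there as in preparation. We do not prove the corresponding statement for the Boolean model; see Section 7.

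## 2 Preliminaries

Let $d\ge2$. Under $\mathbb P_p$ the edges of $\mathbb Z^d$ are open independently with probability $p$, and $\mathbb P:=\mathbb P_{p_c}$. Let $C(x)$ be the cluster of $x$, and let $\theta(p):=\mathbb P_p\{\#C(0)=\infty\}$. We use the Harris inequality, the BK inequality and Russo's formula as in Grimmett (1999).

Write $|\cdot|$ for the maximum norm. For $r\ge0$ put $\Lambda_r(x):=\{y:|y-x|\le r\}$ and $\partial\Lambda_r(x):=\{y:|y-x|=\lfloor r\rfloor\}$, omitting $x$ when $x=0$. An edge is *in* a set if both its endpoints are. We write $A\leftrightarrow B$ *off* $W$ if some open path from $A$ to $B$ has no vertex in $W$. Set
$$\pi(r):=\mathbb P\{0\leftrightarrow\partial\Lambda_r\},\qquad \pi(r,R):=\mathbb P\{\Lambda_r\leftrightarrow\partial\Lambda_R\}.$$
Constants $c,C\in(0,\infty)$ may change from line to line, and $\asymp$ denotes equality up to such constants. We use the following four properties.

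- **(H1)** $\pi(r,R)\le C\pi(R)/\pi(r)$ for $1\le r\le R$.
- **(H2)** For some integer $K_0\ge2$ and all $x\ne0$, we have $\mathbb P\{0\leftrightarrow x\text{ in }\Lambda_{K_0|x|}\}\ge c\,\pi(|x|)^2$.
- **(H3)** $\mathbb P\{0\leftrightarrow\partial\Lambda_n,\ \#(C(0)\cap\Lambda_n)\le\varepsilon n^d\pi(n)\}\le C\varepsilon^2\pi(n)$ for $n\in\mathbb N$ and $\varepsilon>0$.
- **(H4)** $\pi(n)\le Cn^{-\alpha}$ for some $\alpha\in(0,1)$ and all $n\in\mathbb N$.

Property (H4) is classical for $d=2$ and is proved in [OA] for $d\ge3$. For $d=3$, properties (H1)–(H3) are results of Guo, Li and Zeng (2026), who have a stretched exponential bound in place of $\varepsilon^2$. *From now on we assume (H1)–(H4).*

By independence, $\pi(R)\le\pi(r)\pi(r,R)$. Also $\pi(n,2n)\ge c$, by Kesten (1982, Theorem 5.1) and sharpness of the phase transition. Hence (H1) gives
$$\pi(2r)\ge c\,\pi(r)\quad(r\ge0),\qquad \pi(r,R)\asymp\pi(R)/\pi(r)\quad(1\le r\le R).\tag{2.1}$$
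We often use this without mention.

An open path from $\Lambda_R$ to $\partial\Lambda_{4R}$ exists with probability at least $c$. For $r\le R/4$ it visits at least $cR/r$ boxes of a grid of mesh $r$ from which it provides two disjoint arms to distance $R/2$. As in van den Berg and Kesten (1985), the BK inequality gives $(R/r)^d\pi(r,R/2)^2\ge cR/r$. Therefore
$$\pi(R)^2\ge c\,(r/R)^{d-1}\pi(r)^2,\qquad 1\le r\le R.\tag{2.2}$$

We shall often condition on the states of some edges. For this reason $\mathbb Q$ denotes an arbitrary product measure, with edge probabilities in $[0,1]$. Given $\mathbb Q$ and vertex sets $A,A'$, we call a box *free* if it is disjoint from $A\cup A'$ and every edge in it has probability $p_c$. When only one set is under discussion, take $A'=\varnothing$. Let $E:=\{A\leftrightarrow A'\}$, let $E(x,\rho)$ be the event that $A\leftrightarrow A'$ without using any edge in $\Lambda_\rho(x)$, and put
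$$\mathrm{Piv}(x,\rho):=E\setminus E(x,\rho).$$

Finally, we need the two-function inequality of O'Donnell, Saks, Schramm and Servedio (2005). Let $F,G$ be events in a finite product space. Suppose a decision tree determines $F$ and examines coordinate $i$ with probability $\delta_i$. Then
$$\mathrm{Cov}(\mathbf 1_F,\mathbf 1_G)\le\sum_i\delta_i\,\mathrm{Inf}_i(G),\tag{2.3}$$
where $\mathrm{Inf}_i(G)$ is the probability that resampling coordinate $i$ changes $\mathbf 1_G$.

## 3 Main results

### 3.1 The percolation function near the critical value

**Theorem 3.1.** *Let $d\ge2$ and assume (H1)–(H4). Then there exist $b\in(0,1)$ and $c>0$ such that*
$$\theta(p)\ge c\,(p-p_c)^b,\qquad p_c\le p\le1.$$

We prove this in Section 6. Recall that $\theta$ is analytic on $(p_c,1)$ (Georgakopoulos and Panagiotis 2023).

**Corollary 3.2.** *With $b$ as above,*
$$\limsup_{p\downarrow p_c}\,(p-p_c)^{1-b}\theta'(p)>0,\qquad \liminf_{p\downarrow p_c}\,(p-p_c)^{2-b}\theta''(p)<0.$$

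*Proof.* By (H4) and right-continuity, $\theta(p)\to0$ as $p\downarrow p_c$. If the second inequality failed, integration would show that the first fails. If the first failed, integration would give $\theta(p)=o((p-p_c)^b)$. ∎

**Remark 3.3.** The capacity functional $\theta_L(p):=\mathbb P_p\{L\leftrightarrow\infty\}$ of a finite non-empty set $L$ lies between $\theta(p)$ and $\#L\,\theta(p)$. Thus its critical exponent, if it exists, is also strictly less than 1.

### 3.2 A Beurling estimate

The next result says that a cluster which comes close to the origin obstructs an independent arm from the origin. The exceptional probability is smaller than any prescribed power of the scale, which lets us apply the result at all boundary points of a cluster at once.

**Theorem 3.4.** *Assume (H1)–(H4). For each $N>0$ there is $\zeta\in(0,1]$ such that, for all large $n$, the following holds with $\mathbb P$-probability at least $1-n^{-N}$. Let $W$ be any cluster of the configuration restricted to $\Lambda_n\setminus\Lambda_1$ which meets both $\partial\Lambda_2$ and $\partial\Lambda_n$. Then*
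$$\mathbb Q\{0\leftrightarrow T\text{ off }W\}\le n^{-\zeta}\,\mathbb Q\{0\leftrightarrow T\}+n^{-N}\,\mathbb Q\{\Lambda_n\leftrightarrow T\}\tag{3.1}$$
*for every product measure $\mathbb Q$ and vertex set $T$ for which $\Lambda_n$ is free.*

In (3.1) the set $W$ is held fixed. The proof is in Section 5.

## 4 Preparatory results

The aim of this section is Lemma 4.6, which glues two arbitrary sets that are likely to reach a common region. It is close to the quasi-multiplicativity hypothesis of Basu and Sapozhnikov (2017). We begin with a version for boxes of the fluctuation argument of Aizenman, Kesten and Newman (1987).

**Lemma 4.1.** *Let $1\le\rho\le\rho'\le R$ with $\pi(\rho,\rho')\le1/2$, and let $\Lambda_{2R}(v)$ be free. If the points of $X\subset\Lambda_R(v)$ are at mutual distances greater than $2\rho'$, then*
$$\sum_{x\in X}\mathbb Q(\mathrm{Piv}(x,\rho))\le2\big(\#X\;\pi(\rho',R)\,\mathbb Q(E)\big)^{1/2}.$$

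*Proof.* Let $G_x:=\{\Lambda_\rho(x)\leftrightarrow\partial\Lambda_{\rho'}(x)\}$ and $\xi_x:=\mathbf 1_{G_x}-\mathbb Q(G_x)$. The event $E(x,\rho)$ is increasing and $\mathrm{Piv}(x,\rho)\subset G_x$. So the Harris inequality gives
$$\mathbb E_{\mathbb Q}[\mathbf 1_E\xi_x]\ge\tfrac12\mathbb Q(\mathrm{Piv}(x,\rho)).$$

Let $I_x$ be the indicator of $\{A\leftrightarrow\Lambda_{\rho'}(x)\}$. It does not depend on the edges in $\Lambda_{\rho'}(x)$, and when it vanishes, neither does $E$. Hence we may replace $\xi_x$ by $\xi_xI_x$ above.

These variables are orthogonal. Indeed, take $x\ne y$ and condition on the edges in neither box. If these edges join $A$ to neither box, then $I_x=I_y=0$. If they join $A$ to the box of $x$, say, then $I_x=1$ and $\xi_xI_y$ does not depend on the box of $y$, so the product has conditional mean zero. Since $\mathbb E_{\mathbb Q}I_x\le\pi(\rho',R)$, the result follows from the Cauchy–Schwarz inequality. ∎

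Put $f(r):=r^d\pi(r)^3$. That the one-arm exponent is at most $d/3$ is known; see Dewan and Muirhead (2023). We need a strict inequality.

**Proposition 4.2.** *There is $a>0$ such that $f(R)\ge c(R/r)^af(r)$ for $1\le r\le R$.*

*Proof.* Fix integers $r\ge1$ and $K\ge10$. Put $R:=Kr$ and $\varpi:=\pi(R)/\pi(r)$, so that $f(R)/f(r)=K^d\varpi^3$. No constant below depends on $r$ or $K$.

*Step 1.* We show that $K^d\varpi^3\ge c$, using (2.3) in the spirit of Hutchcroft (2020). We may assume that $\varpi$ is small.

Let $\mathbb Q$ be critical percolation in $\Lambda:=\Lambda_{2K_0R}$, with all other edges closed. Let $\mathbb L:=r\mathbb Z^d\cap\Lambda$ and $u(x):=\pi(|x|\vee r)/\pi(r)$. Considering two disjoint annuli, we have
$$\mathbb Q\{\Lambda_r(x)\leftrightarrow\Lambda_r(y)\}\le Cu(x-y)^2.$$
Summing over dyadic shells and using (2.2),
$$\sum_{x\in r\mathbb Z^d,\,|x|\le\rho}u(x)^2\le C(\rho/R)K^d\varpi^2,\qquad r\le\rho\le4K_0R.\tag{4.1}$$

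For $y\in\mathbb L$ with $R\le|y|\le2R$, let $E_y:=\{\Lambda_r\leftrightarrow\Lambda_r(y)\}$. Let $Z$ be the number of these events that occur. Since $\mathbb Q\{0\leftrightarrow y\}\le\pi(r)^2\mathbb Q(E_y)$, (H2) gives $\mathbb E_{\mathbb Q}Z\ge cK^d\varpi^2$. Also $\mathbb Q\{Z>0\}\le C\varpi\le1/2$. By the Cauchy–Schwarz inequality, $\mathrm{Var}\,Z\ge cK^{2d}\varpi^3$.

Partition the edges in $\Lambda$ into blocks indexed by $x\in\mathbb L$, with block $x$ in $\Lambda_r(x)$. We can determine $E_y$ by exploring from $\Lambda_r(y)$ one block at a time. This examines block $x$ with probability at most $Cu(x-y)^2$, and the sum of these probabilities over $y$ is at most $CK^d\varpi^2$. Summing (2.3) over all pairs of events yields
$$\sum_y\sum_x\mathrm{Inf}_x(E_y)\ge cK^d\varpi.$$
Hence we can fix $y$ such that, with $A=\Lambda_r$ and $A'=\Lambda_r(y)$,
$$\sum_{x\in\mathbb L}\mathbb Q(\mathrm{Piv}(x,r))\ge c\varpi.\tag{4.2}$$

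Let $M_x$ be the increasing event that $\Lambda_r(x)$ is joined to $A$ and to $A'$ by edge-disjoint open paths. Then
$$\mathrm{Piv}(x,r)\subset M_x,\qquad \mathbb Q(M_x)\le Cu(x)^2u(x-y)^2.\tag{4.3}$$
By (4.1), $\sum_x\mathbb Q(M_x)\le CK^d\varpi^4$. Comparing with (4.2) completes the step. With (2.1), it shows that $f(t)\ge cf(s)$ whenever $1\le s\le t$.

*Step 2.* We show that $f(Kr)\ge2f(r)$ if $K$ is a sufficiently large constant. The proposition then follows by iteration.

Suppose that $f(Kr)<2f(r)$. By Step 1,
$$\pi(t)/\pi(s)\asymp(s/t)^{d/3},\qquad r\le s\le t\le R.\tag{4.4}$$
In particular the right side of (4.2) is of order $K^d\varpi^4$. Let $X$ consist of those $x\in\mathbb L$ at distance more than $\kappa R$ from $0$, $y$ and $\partial\Lambda$. By (4.1) and (4.3), we can fix a small constant $\kappa>0$ such that, for large $K$,
$$\sum_{x\in X}\mathbb Q(\mathrm{Piv}(x,r))\ge cK^d\varpi^4.\tag{4.5}$$

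Put $z_x(s):=\mathbb Q(M_x\setminus E(x,s))$, which is nondecreasing in $s$. We claim that there is a constant $k$ such that
$$\sum_{x\in X}\big(z_x(3s)-z_x(s/k)\big)\ge cK^d\varpi^4,\qquad kr\le s\le\kappa R/10.\tag{4.6}$$
Summing this over $s=kr(3k)^j$ contradicts $\sum_x\mathbb Q(M_x)\le CK^d\varpi^4$ when $K$ is large.

To prove (4.6), partition $X$ into at most $C(R/s)^d$ cells $X_v\subset\Lambda_s(v)$, with $v\in X$. Let $H_v$ be the event that $A$ and $A'$ are both joined to $\Lambda_{2s}(v)$ but $E(v,2s)$ fails. This event depends only on the edges not in $\Lambda_{2s}(v)$, and it contains $\mathrm{Piv}(x,r)$ for $x\in X_v$. Let $\mathbb Q_v$ be the conditional law given those edges. Put
$$m:=(s/r)^d\pi(r,s)^2,\qquad w_v:=m^{-1}\sum_{x\in X_v}\mathbb Q_v(\mathrm{Piv}(x,r)).$$

By the BK inequality, $\mathbb Q(H_v)\le C(\varpi\,\pi(R)/\pi(s))^2$, so that $m\sum_v\mathbb Q(H_v)\le CK^d\varpi^4$. In view of (4.5), there is therefore a constant $w_*>0$ with
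$$m\sum_v\mathbb E_{\mathbb Q}[w_v;\,H_v,\ w_v\ge w_*]\ge cK^d\varpi^4.\tag{4.7}$$

By (4.4) we have $\pi(r,\rho')\le1/2$ for $\rho'$ a constant multiple of $r$. Take $k\ge\rho'/r$. Split $X_v$ into boundedly many separated sets and apply Lemma 4.1 to $\mathbb Q_v$. Since $(s/r)^d\pi(r,s)^3\asymp1$, this gives $w_v\le C\,\mathbb Q_v(E)^{1/2}$. So $w_v\ge w_*$ implies $\mathbb Q_v(E)\ge q_*$, for a constant $q_*>0$ not depending on $k$.

Now choose $k$ so large that $\pi(s/k,s)\le q_*/2$. When $w_v\ge w_*$ we then have $\mathbb Q_v(E(x,s/k))\ge q_*/2$ for $x\in X_v$. By the Harris inequality,
$$\mathbb Q_v\big(M_x\cap E(x,s/k)\big)\ge\tfrac12q_*\,\mathbb Q_v(\mathrm{Piv}(x,r)).$$
On $H_v$ the event $E(x,3s)$ fails. Thus (4.6) follows from (4.7). ∎

The strict inequality allows us to sum over scales in the next proof.

**Lemma 4.3.** *If $R\in\mathbb N$ and $\Lambda_{2R}(v)$ is free, then*
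$$\sum_{z\in\Lambda_R(v)}\mathbb Q\{A\leftrightarrow z\}\,\mathbb Q\{A'\leftrightarrow z\}\le CR^d\pi(R)^2\,\mathbb Q\{A\leftrightarrow A'\}^{1/2}.$$

*Proof.* Fix a large constant $D$. Let $m\ge1$ be minimal with $D^m\pi(R)>\pi(1)$. Put $\rho_0:=R$ and $\rho_m:=0$. For $0<i<m$, let $\rho_i$ be the largest integer with $\pi(\rho_i)\ge D^i\pi(R)$.

By (2.1), $\pi(\rho_i)\le CD^i\pi(R)$ for all $i\le m$, with $C$ independent of $D$. So we can choose $D$ such that $\rho_i\le\rho_{i-1}/2$ and $\pi(\rho_i,\rho_{i-1})\le1/2$ for $0<i<m$.

Fix $z$. Let $X_i$ and $X_i'$ be the conditional probabilities of $\{A\leftrightarrow z\}$ and $\{A'\leftrightarrow z\}$, given the edges not in $\Lambda_{\rho_i}(z)$. They are increasing functions of the configuration, bounded by $\pi(\rho_i)$. Set
$$Y_i:=\mathbb E_{\mathbb Q}[X_iX_i';\,E(z,\rho_i)^c].$$
Then $Y_m=0$. By the Harris inequality,
$$\mathbb Q\{A\leftrightarrow z\}\,\mathbb Q\{A'\leftrightarrow z\}\le Y_0+\pi(R)^2\mathbb Q(E).$$
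Applying it conditionally, we also have
$$Y_i\le\mathbb E_{\mathbb Q}[X_{i+1}X'_{i+1};\,E(z,\rho_i)^c]\le Y_{i+1}+\pi(\rho_{i+1})^2\,\mathbb Q(\mathrm{Piv}(z,\rho_i)).$$

For $i=0$ the last term is at most $C\pi(R)^2\mathbb Q(E)$. For $0<i<m$, put $\rho':=\rho_{i-1}$ and apply Lemma 4.1 to each residue class of $z$ modulo $2\rho'+1$. The sum over $z$ of the last term is then at most
$$C\pi(\rho')^2R^d\big((\rho'/R)^d\pi(\rho',R)\mathbb Q(E)\big)^{1/2}\le CR^d\pi(R)^2\,\mathbb Q(E)^{1/2}\big(f(\rho')/f(R)\big)^{1/2}.$$
By Proposition 4.2 the final factor has a bounded sum over $i$. ∎

Next we pass from averaged to pointwise bounds. Write
$$m_R(x):=\frac{1}{R^d\pi(R)}\sum_{z\in\Lambda_R(x)}\mathbb Q\{A\leftrightarrow z\}.$$

**Lemma 4.4.** *There is a constant $L$ with the following property. If $R\in\mathbb N$ and $\Lambda_{LR}(x)$ is free, then $\mathbb Q\{A\leftrightarrow y\}\ge c\,m_R(x)^4\pi(R)$ for all $y\in\Lambda_{4R}(x)$.*

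*Proof.* Take $L:=15K_0+30$. First let $6R\le|y-x|\le14R$. Condition on the edges in $\Lambda_R(y)$, apply Lemma 4.3 with $v=x$ and $A'=\{y\}$, and take expectations.

On the left, use the Harris inequality and the bound $\mathbb Q\{y\leftrightarrow z\}\ge c\pi(R)^2$ from (H2). On the right, the conditional probability vanishes unless $y\leftrightarrow\partial\Lambda_R(y)$, and we use the Cauchy–Schwarz inequality. The result is
$$m_R(x)R^d\pi(R)^3\le CR^d\pi(R)^2\big(\pi(R)\,\mathbb Q\{A\leftrightarrow y\}\big)^{1/2}.$$
That is, $\mathbb Q\{A\leftrightarrow y\}\ge c\,m_R(x)^2\pi(R)$.

In particular $m_R(x')\ge c\,m_R(x)^2$ for $x':=x+10Re_1$. Every $y\in\Lambda_{4R}(x)$ satisfies $6R\le|y-x'|\le14R$, so we may repeat the argument with $x'$ in place of $x$. ∎

The next lemma is the only place where (H3) is used.

**Lemma 4.5.** *For each $\delta>0$ there is $\varepsilon>0$ such that the following holds whenever $R\in\mathbb N$, $R'>2R$ and $\pi(2R,R')\le1/2$. With $\mathbb P$-probability at least $1-\delta$, every cluster of the configuration in $\Lambda_{R'}$ that meets both $\Lambda_R$ and $\partial\Lambda_{R'}$ has more than $\varepsilon R^d\pi(R)$ vertices in $\Lambda_{2R}$.*

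*Proof.* Let $C'(z)$ be the cluster of $z$ in $\Lambda_{R'}$. Given $C'(z)$, with probability at least $1/2$ no other such cluster joins $\Lambda_{2R}$ to $\partial\Lambda_{R'}$. In that case $C(z)$ and $C'(z)$ agree in $\Lambda_{2R}$. So if $n\le R$ and $\Lambda_n(z)\subset\Lambda_{2R}$, then (H3) gives
$$\mathbb P\{z\leftrightarrow\partial\Lambda_n(z),\ \#(C'(z)\cap\Lambda_n(z))\le v\}\le\frac{Cv^2}{n^{2d}\pi(R)}.\tag{4.8}$$

Put $V:=R^d\pi(R)$, $\varepsilon_k:=\varepsilon^{(3/2)^k}$ and $n_k:=\lfloor2^{-k-1}R\rfloor$. Let $s_0:=2R$ and $s_{k+1}:=s_k-n_k$, so that $s_k\ge R$.

Suppose a cluster $W$ violates the conclusion. Since $W$ meets $\Lambda_R$ and $\varepsilon_k\to0$, there is $k\ge0$ with
$$1\le\#(W\cap\Lambda_{s_k})\le\varepsilon_kV,\qquad\#(W\cap\Lambda_{s_{k+1}})>\varepsilon_{k+1}V.$$
For small $\varepsilon$, the first condition forces $R\ge2^{k+2}$, and hence $n_k\ge2^{-k-2}R$.

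Every $z\in W\cap\Lambda_{s_{k+1}}$ satisfies the event in (4.8), with $n=n_k$ and $v=\varepsilon_kV$. The expected number of $z\in\Lambda_{s_{k+1}}$ satisfying that event is at most $C4^{dk}\varepsilon_k^2V$. By Markov's inequality, a violation has probability at most $C\sum_k4^{dk}\varepsilon_k^{1/2}$, which tends to zero with $\varepsilon$. ∎

Put $\sigma:=\alpha/2$ and $g_j:=-\log_8\pi(8^j)-\sigma j$. Call the scale $r=8^j$ *regular* if $g_j\ge g_i$ for all $0\le i\le j$. The increments of $g$ are bounded by (2.1), and $g_j\ge\sigma j-C$ by (H4). Hence, for large $n$, there are at least $c\log n$ regular scales below $n$. For regular $r$ we have
$$\pi(r)\le C(\rho/r)^\sigma\pi(\rho),\qquad1\le\rho\le r.\tag{4.9}$$

**Lemma 4.6.** *Given $\kappa,\delta\in(0,1)$, there is $c_1>0$ such that the following holds for all large regular $r$. Let $D\subset\Lambda_{8r}$ be a connected set such that $\Lambda_{\kappa r}(x)$ is free for every $x\in D$. Suppose that $\mathbb Q\{A\leftrightarrow D\}\ge\delta$.*

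*(i) For every $y\in D$ we have $\mathbb Q\{A\leftrightarrow y\}\ge c_1\pi(r)$.*

*(ii) If also $\mathbb Q\{A'\leftrightarrow D\}\ge\delta$, then $\mathbb Q\{A\leftrightarrow A'\}\ge c_1$.*

*Proof.* Constants here may depend on $\kappa$ and $\delta$. By (4.9) there is an integer $R\ge cr$ with $2LR\le\kappa r$ and $\pi(2R,\kappa r)\le1/2$. Let $D_0$ be a maximal subset of $D$ whose points are at mutual distances greater than $R$. Then $\#D_0\le C$, and $D_0$ is connected by steps of length at most $3R$.

Some $x\in D_0$ has $\mathbb Q\{A\leftrightarrow\Lambda_R(x)\}\ge\delta/\#D_0$. Apply Lemma 4.5 in $\Lambda_{\kappa r}(x)$, with half this number as the error probability. It gives $m_{2R}(x)\ge c$.

A bounded number of applications of Lemma 4.4 now gives $\mathbb Q\{A\leftrightarrow y\}\ge c\pi(r)$ for all $y$ within distance $R$ of $D_0$. This proves (i). In case (ii) the same bound holds for $A'$, and we apply Lemma 4.3 at any point of $D_0$. ∎

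## 5 Proof of Theorem 3.4

Let $r$ be regular. Consider an annulus
$$\mathbb A:=\{x:s\le|x|\le S\},\qquad s\in[2r,3r]\cap\mathbb N,\quad S\in[5r,6r]\cap\mathbb N.\tag{5.1}$$
A *crossing* is an open path in $\mathbb A$ from $\partial\Lambda_s$ to $\partial\Lambda_S$. A *crossing cluster* is a cluster of the configuration in $\mathbb A$ that contains a crossing. Let $U$ be the event that there is a crossing, and $U(W)$ the event that there is one off $W$. Define the increasing set function
$$\mathrm{cut}(W):=\mathbb P(U)-\mathbb P(U(W)).$$

In the plane, any set that crosses the annulus blocks an independent crossing with probability bounded below. In higher dimensions one cannot expect this for thin sets. The next lemma shows that it nevertheless holds for the sets that actually occur as crossing clusters.

**Lemma 5.1.** *For each $\delta>0$ there is $\eta>0$ such that the following holds for all large regular $r$ and all annuli (5.1). With $\mathbb P$-probability at least $1-\delta$, there are at most $1/\eta$ crossing clusters, and each crossing cluster $W$ has $\mathrm{cut}(W)>\eta$.*

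*Proof.* By (4.9), choose an integer $R\in[cr,r/8]$ with $\pi(2R,r/2)\le1/2$. Cover $\partial\Lambda_{4r}$ by boundedly many boxes $\Lambda_R(x)$ with $|x|=4r$. Every crossing joins one of these to the corresponding $\partial\Lambda_{r/2}(x)$. By the Harris inequality,
$$1-\mathbb P(U)\ge c.\tag{5.2}$$

Let $\mathbb S$ be the set of $z$ with $\big||z|-4r\big|\le r/4$. By Lemma 4.5 there is $\varepsilon=\varepsilon(\delta)>0$ such that, with probability at least $1-\delta/3$, every crossing cluster has at least $\varepsilon r^d\pi(r)$ vertices in $\mathbb S$. The expected number of vertices of $\mathbb S$ in crossing clusters is at most $Cr^d\pi(r)$. By Markov's inequality, outside a further event of probability $\delta/3$ there are at most $C/(\varepsilon\delta)$ crossing clusters.

Fix $z\in\mathbb S$. Let $C_z$ be its cluster in $\mathbb A$, and put $F:=\mathbf 1\{\mathrm{cut}(C_z)\le\eta\}$. This is a decreasing function of the configuration, so $\mathbb E[F]\,\mathbb P(U)\ge\mathbb E[F\mathbf 1_U]$. Given $C_z$, the edges with no endpoint in $C_z$ have their original law. Consequently
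$$\mathbb E[F\,\mathrm{cut}(C_z)]\ge\mathbb E[F;\ C_z\text{ is the only crossing cluster}]\ge c\,\mathbb E[F;\ C_z\text{ is a crossing cluster}],\tag{5.3}$$
where the second inequality uses (5.2).

We now bound the left side from above. If $W\subset\Lambda_\rho(z)$ with $\rho\le r/2$, then $\mathrm{cut}(W)\le\pi(\rho,r/2)^2$ by the BK inequality. Let $\rho_0\le r/2$ be a power of 2, and decompose according to the radius of $C_z$. Using (4.9),
$$\mathbb E[F\,\mathrm{cut}(C_z)]\le\eta\,\pi(\rho_0)+\sum_{\rho=1,2,4,\dots,\rho_0}\pi(\rho/2)\,\pi(\rho,r/2)^2\le\eta\,\pi(\rho_0)+C(\rho_0/r)^\sigma\pi(r).$$
Choose first $\rho_0/r$ small and then $\eta$ small. By (2.1), the right side becomes an arbitrarily small multiple of $\pi(r)$.

Summing (5.3) over $z$, we can thus make the expected number of vertices of $\mathbb S$ in crossing clusters with $\mathrm{cut}\le\eta$ smaller than $(\delta/3)\varepsilon r^d\pi(r)$. Markov's inequality completes the proof. ∎

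We next show that the blocking persists under arbitrary boundary conditions.

**Lemma 5.2.** *Let $\delta\in(0,1)$, and let $\eta$ be as in Lemma 5.1. There is $\eta'\in(0,1)$ such that, for each large regular $r$, some annulus (5.1) has the following property. If $\mathrm{cut}(W)>\eta$, the box $\Lambda_{8r}$ is free for $\mathbb Q$ and $T$, and $\mathbb Q\{T\leftrightarrow\Lambda_{7r}\}\ge\delta$, then*
$$\mathbb Q\big(\{0\leftrightarrow T\}\setminus U(W)\big)\ge\eta'\pi(r).$$

*Proof.* Put $k:=\lceil2/\eta\rceil$ and $w:=\lfloor r/k\rfloor$. The crossing probabilities of the annuli with radii $3r-iw$ and $5r+iw$ are nonincreasing in $i\in\{0,\dots,k\}$. So two consecutive ones differ by at most $\eta/2$. Let $\mathbb A$ be the narrower of these two annuli, and let $U^+$ be the event that the wider one is crossed. Then $\mathbb P(U^+\setminus U(W))\ge\eta/2$.

By Lemma 5.1 with $\eta/4$ in place of $\delta$, there is $N_0$ such that $\mathbb A$ has more than $N_0$ crossing clusters with probability at most $\eta/4$. Hence, with probability at least $\eta/8$, the configuration $\omega$ in $\mathbb A$ has these three properties:

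- $U(W)$ fails;
- there are at most $N_0$ crossing clusters;
- $\mathbb P(U^+\mid\omega)\ge\eta/8$.

Fix such an $\omega$. Under $\mathbb Q(\cdot\mid\omega)$, some crossing cluster $\Gamma$ of $\omega$ has probability at least $\eta/(8N_0)$ of being joined to both of the sets
$$D:=\Lambda_{s-w},\qquad D':=\{x:S+w\le|x|\le7r\}.$$
Also $T\leftrightarrow D'$ with conditional probability at least $\delta$.

Apply Lemma 4.6 to this conditional measure, with $\kappa=1/(4k)$. Part (i) for $D$ shows that $\Gamma\leftrightarrow0$ has probability at least $c\pi(r)$. Part (ii) for $D'$ shows that $\Gamma\leftrightarrow T$ has probability at least $c$. Since $\Gamma$ is connected, the Harris inequality gives $\mathbb Q(0\leftrightarrow T\mid\omega)\ge c\pi(r)$, with $c$ depending only on $\delta$. Now average over $\omega$. ∎

*Proof of Theorem 3.4.* Let $\delta>0$ be small. Let $r_1>\dots>r_J$ be the regular scales at most $n/8$ that are large enough for Lemmas 5.1 and 5.2. For large $n$ we have $J\ge c\log n$, with $c$ independent of $\delta$. So we can fix $\delta$ such that $2^J\delta^{J/4}\le n^{-N}$.

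Let $\mathbb A_j$ be the annulus given by Lemma 5.2 at scale $r_j$, with corresponding $U_j(\cdot)$ and $\mathrm{cut}_j$. These annuli are disjoint. By Lemma 5.1, the probability that at least half of them contain a crossing cluster with $\mathrm{cut}_j\le\eta$ is at most $2^J\delta^{J/2}\le n^{-N}$.

Any $W$ as in the theorem contains a crossing cluster of every $\mathbb A_j$. It therefore suffices to prove (3.1) for a fixed set $W$ such that $\mathrm{cut}_j(W)>\eta$ for at least $J/2$ indices $j$.

Let $\mathcal F_j$ be generated by the edges not in $\Lambda_{8r_j}$, and let $\mathcal F_{J+1}$ be the full $\sigma$-field. Since $8r_{j+1}\le r_j$, the events $U_j(W)$ and $\{T\leftrightarrow\Lambda_{7r_j}\}$ belong to $\mathcal F_{j+1}$. Put
$$X_j:=\mathbb Q(0\leftrightarrow T\mid\mathcal F_j),\qquad q_j:=\mathbb Q(T\leftrightarrow\Lambda_{7r_j}\mid\mathcal F_j).$$
Call $j$ *active* if $\mathrm{cut}_j(W)>\eta$ and $q_j\ge\delta$. Since $X_j\le\pi(r_j)$, Lemma 5.2 gives
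$$\mathbb E_{\mathbb Q}[X_{j+1}\mathbf 1_{U_j(W)}\mid\mathcal F_j]\le\big(1-\eta'\mathbf 1\{j\text{ active}\}\big)X_j.$$
Hence
$$X_j\prod_{i<j}\frac{\mathbf 1_{U_i(W)}}{1-\eta'\mathbf 1\{i\text{ active}\}},\qquad 1\le j\le J+1,$$
is a supermartingale. If $0\leftrightarrow T$ off $W$, then all the events $U_j(W)$ occur. Therefore
$$\mathbb Q\{0\leftrightarrow T\text{ off }W,\text{ at least }J/4\text{ indices are active}\}\le(1-\eta')^{J/4}\,\mathbb Q\{0\leftrightarrow T\}.$$

Suppose instead that $0\leftrightarrow T$ and fewer than $J/4$ indices are active. Then $T\leftrightarrow\Lambda_n$, which is an event in $\mathcal F_1$. Moreover, for at least $J/4$ indices $j$ we have $T\leftrightarrow\Lambda_{7r_j}$ although $q_j<\delta$. By successive conditioning and a union bound over the set of indices, this has probability at most $2^J\delta^{J/4}\mathbb Q\{\Lambda_n\leftrightarrow T\}$. Adding the two bounds gives (3.1). ∎

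## 6 Proof of Theorem 3.1

We first show that it is enough to produce clusters of polynomial size. The first lemma adapts an argument of Duminil-Copin and Tassion (2016). The second uses sprinkling as in Grimmett and Marstrand (1990).

**Lemma 6.1.** *For every finite non-empty $W\subset\mathbb Z^d$ and $p\ge p_c$,*
$$\mathbb P_p\{W\not\leftrightarrow\infty\}\le\exp\big(-c(p-p_c)(\#W)^{\alpha/d}\big).$$

*Proof.* For finite $S\supset W$, put $\varphi(S):=\sum\mathbb P\{W\leftrightarrow x\text{ in }S\}$, where the sum is over adjacent pairs $x\in S$, $y\notin S$. For $m$ large, the BK inequality gives $\mathbb P\{W\leftrightarrow\partial\Lambda_m\}\le C\varphi(S)\pi(m)$.

For $x,y\in W$ and large $m$ we have $\mathbb P\{x\leftrightarrow\partial\Lambda_m\}\ge c\pi(m)$ and
$$\mathbb P\{x\leftrightarrow\partial\Lambda_m,\ y\leftrightarrow\partial\Lambda_m\}\le C\pi(|x-y|)\pi(m).$$
Indeed, when $\ell:=|x-y|\ge3$ the left side is at most $\pi(\ell/3)^2\pi(2\ell,m/2)$, and the other case is immediate. By (H4), $\sum_{y\in W}\pi(|x-y|)\le C(\#W)^{1-\alpha/d}$. The second moment method gives $\mathbb P\{W\leftrightarrow\partial\Lambda_m\}\ge c(\#W)^{\alpha/d}\pi(m)$. Thus $\varphi(S)\ge c(\#W)^{\alpha/d}$.

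Take $n$ with $W\subset\Lambda_{n-1}$. Let $\mathcal S$ be the set of vertices of $\Lambda_n$ not joined to $\partial\Lambda_n$. The event $\{\mathcal S=S\}$ is independent of the edges in $S$. On this event, with $S\supset W$, an edge from $x\in S$ to $y\notin S$ is pivotal for $\{W\leftrightarrow\partial\Lambda_n\}$ whenever $W\leftrightarrow x$ in $S$. By Russo's formula, for $p\ge p_c$,
$$-\frac{d}{dp}\mathbb P_p\{W\subset\mathcal S\}\ge\mathbb E_p[\varphi(\mathcal S);\,W\subset\mathcal S]\ge c(\#W)^{\alpha/d}\,\mathbb P_p\{W\subset\mathcal S\}.$$
Integrate and let $n\to\infty$. ∎

**Lemma 6.2.** *Let $B:=3d/\alpha$. For all small $\varepsilon>0$,*
$$\theta(p_c+3\varepsilon)\ge\tfrac12\,\mathbb P_{p_c+2\varepsilon}\{\#C(0)\ge\varepsilon^{-B}\}.$$

*Proof.* Put $p:=p_c+2\varepsilon$ and use the usual monotone coupling. Condition on the $p$-cluster of the origin being a finite set $W$ with $\#W\ge\varepsilon^{-B}$. Let $Y$ be the number of edges leaving $W$ whose outer endpoint is joined to infinity off $W$ by $p$-open edges. The conditioning does not affect the law of $Y$, and $\mathbb E(1-p)^Y=\mathbb P_p\{W\not\leftrightarrow\infty\}$.

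The edges leaving $W$ are $(p+\varepsilon)$-open independently, each with conditional probability at least $\varepsilon$. Write $1-\varepsilon=(1-p)^t$, so that $c\varepsilon\le t\le1$. By Jensen's inequality and Lemma 6.1, the conditional probability that the $(p+\varepsilon)$-cluster of the origin is finite is at most
$$\mathbb E(1-\varepsilon)^Y\le\big(\mathbb E(1-p)^Y\big)^t\le\exp(-c\varepsilon^2\varepsilon^{-3})\le\tfrac12.\qquad∎$$

*Proof of Theorem 3.1.* We refine the differential inequality of Aizenman and Barsky (1987); see Grimmett (1999, Section 5.3). Let $\mathcal G$ be a random set containing each vertex independently with probability $h\in(0,1)$. Put
$$M=M(p,h):=\mathbb P_p\{0\leftrightarrow\mathcal G\},\qquad u(y,W):=\mathbb P_p\{y\leftrightarrow\mathcal G\text{ off }W\}\le M.$$
For an ordered pair $(x,y)$ of neighbours, let $C^{xy}$ be the cluster of $x$ when the edge $\{x,y\}$ is closed. Set
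$$w_{xy}:=\mathbf 1\{0\in C^{xy},\,y\notin C^{xy}\}\,(1-h)^{\#C^{xy}},\qquad u_{xy}:=u(y,C^{xy}).$$
Russo's formula gives
$$\sum_{(x,y)}\mathbb E_p[w_{xy}u_{xy}]\le\partial_pM.\tag{6.1}$$

Suppose that $0\leftrightarrow\mathcal G$. By Menger's theorem, one of three cases occurs.

- The cluster $C(0)$ contains exactly one vertex of $\mathcal G$. This has probability $h\partial_hM$.
- There are edge-disjoint open paths from $0$ to two distinct vertices of $\mathcal G$. This has probability at most $M^2$.
- There is a last pivotal edge $(x,y)$, and there are two such paths from $y$, off $C^{xy}$.

Conditioning on $C^{xy}$ and using the BK inequality in the third case, we obtain
$$M\le h\partial_hM+M^2+\sum_{(x,y)}\mathbb E_p[w_{xy}u_{xy}^2].\tag{6.2}$$

Let $\varepsilon>0$ be small, and restrict attention to
$$p_c+\varepsilon\le p\le p_c+2\varepsilon,\qquad\varepsilon^{B+11}\le h\le\varepsilon^{B+1}.\tag{6.3}$$
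Here $M\ge\theta(p)\ge c\varepsilon$, by Lemma 6.1. Put $n:=\lceil\varepsilon^{-1/(2d)}\rceil$ and $N:=2d(B+11)$, so that $n^{-N}\le h$. Let $\zeta$ be as in Theorem 3.4, and let $\mathcal B$ be the exceptional event of that theorem.

Let $\mathbb Q$ have parameter $p_c$ in $\Lambda_n$ and $p$ elsewhere. Since $\varepsilon n^d\le1$, the measures $\mathbb Q$ and $\mathbb P_p$ have bounded densities with respect to each other. In particular $\mathbb P_p(\mathcal B)\le Ch$.

Let $x$ be a neighbour of $0$. Suppose that $C^{x0}$ reaches $\partial\Lambda_n$ and that $\mathcal B$ does not occur. Then $C^{x0}$ contains a set $W$ satisfying (3.1). Taking $T=\mathcal G\setminus\Lambda_n$ and averaging over $\mathcal G$, we obtain
$$u(0,C^{x0})\le Chn^d+Cn^{-\zeta}M+Cn^{d-N}M\le\lambda M,\qquad\text{where }\lambda:=C'n^{-\zeta}.\tag{6.4}$$

Split the sum in (6.2) according to whether $u_{xy}\le\lambda M$. By (6.1), the terms for which this holds contribute at most $\lambda M\partial_pM$. By translation invariance, the others contribute at most
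$$M^2\sum_{x\sim0}\mathbb E_p\big[\#C^{x0}\,(1-h)^{\#C^{x0}};\ u(0,C^{x0})>\lambda M\big]\le CM^2\big(n^d+h^{-1}\mathbb P_p(\mathcal B)\big)\le CM^2\varepsilon^{-1/2}.$$
Here we used (6.4) and the bound $k(1-h)^k\le1/h$; infinite clusters contribute zero. Dividing (6.2) by $M$, we have throughout (6.3) that
$$1\le h\,\partial_h\log M+\lambda\,\partial_pM+C\varepsilon^{-1/2}M.\tag{6.5}$$

Let $M^*:=M(p_c+2\varepsilon,\varepsilon^{B+1})$, which is the largest value of $M$ on (6.3). Put $b:=1-\zeta/(2d)\in[3/4,1)$. We claim that $M^*\ge c\varepsilon^b$. This is clear if $M^*\ge\varepsilon^{3/4}$.

Otherwise the last term of (6.5) is at most $1/2$. Integrate (6.5) over (6.3) with respect to $dp\,dh/h$. The total mass is $10\varepsilon\log(1/\varepsilon)$, and $\log M$ varies by at most $2\log(1/\varepsilon)$. Hence
$$5\varepsilon\log(1/\varepsilon)\le2\varepsilon\log(1/\varepsilon)+10\lambda M^*\log(1/\varepsilon).$$
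So $M^*\ge3\varepsilon/(10\lambda)\ge c\varepsilon^b$, as claimed.

Finally, $M^*\le\mathbb P_{p_c+2\varepsilon}\{\#C(0)\ge\varepsilon^{-B}\}+\varepsilon$. By Lemma 6.2, $\theta(p_c+3\varepsilon)\ge c\varepsilon^b$ for all small $\varepsilon$. The theorem follows by monotonicity of $\theta$. ∎

## 7 Final remarks

All our assumptions concern the critical measure only. In dimensions 4 and 5, the inequality $\beta<1$ is thus reduced to (H1)–(H3). Conversely, in any dimension in which $\beta=1$, even in the logarithmic sense expected for $d=6$, at least one of (H1)–(H3) must fail.

The value of $1-b$ given by the proof is very small. Corollary 3.2 controls $\theta''$ only along a sequence. One expects $\theta''(p)$ to be negative, and of order $\theta(p)/(p-p_c)^2$ in absolute value, throughout a right neighbourhood of $p_c$. Our methods do not give this.

Our tools are independence, translation invariance, the Harris and BK inequalities, Russo's formula and (2.3). All have versions for Poisson processes, so we expect Theorem 3.1 to carry over to the Boolean model with bounded radii. To settle the question of Last, Penrose and Zuyev in $\mathbb R^3$ one would also need continuum versions of (H1)–(H4), which we have not established.

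## References

Aizenman, M. and Barsky, D. J. (1987). Sharpness of the phase transition in percolation models. *Comm. Math. Phys.* 108, 489–526.

Aizenman, M., Kesten, H. and Newman, C. M. (1987). Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation. *Comm. Math. Phys.* 111, 505–531.

Barsky, D. J. and Aizenman, M. (1991). Percolation critical exponents under the triangle condition. *Ann. Probab.* 19, 1520–1536.

Basu, D. and Sapozhnikov, A. (2017). Kesten's incipient infinite cluster and quasi-multiplicativity of crossing probabilities. *Electron. Commun. Probab.* 22.

van den Berg, J. and Kesten, H. (1985). Inequalities with applications to percolation and reliability. *J. Appl. Probab.* 22, 556–569.

Borgs, C., Chayes, J. T., Kesten, H. and Spencer, J. (1999). Uniform boundedness of critical crossing probabilities implies hyperscaling. *Random Structures Algorithms* 15, 368–413.

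Chayes, J. T. and Chayes, L. (1986). Inequality for the infinite-cluster density in Bernoulli percolation. *Phys. Rev. Lett.* 56, 1619–1622.

Chayes, J. T. and Chayes, L. (1987). On the upper critical dimension of Bernoulli percolation. *Comm. Math. Phys.* 113, 27–48.

Dewan, V. and Muirhead, S. (2023). Upper bounds on the one-arm exponent for dependent percolation models. *Probab. Theory Related Fields* 185.

Duminil-Copin, H. and Tassion, V. (2016). A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. *Comm. Math. Phys.* 343, 725–745.

Fitzner, R. and van der Hofstad, R. (2017). Mean-field behavior for nearest-neighbor percolation in $d>10$. *Electron. J. Probab.* 22, no. 43.

Georgakopoulos, A. and Panagiotis, C. (2023). Analyticity results in Bernoulli percolation. *Mem. Amer. Math. Soc.* 288.

Grimmett, G. (1999). *Percolation*, 2nd edition. Springer.

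Grimmett, G. R. and Marstrand, J. M. (1990). The supercritical phase of percolation is well behaved. *Proc. Roy. Soc. London Ser. A* 430, 439–457.

Guo, H., Li, X. and Zeng, Y. (2026). Quasi-multiplicativity and scaling relations in three-dimensional critical percolation. arXiv:2612.50439.

Hara, T. and Slade, G. (1990). Mean-field critical behaviour for percolation in high dimensions. *Comm. Math. Phys.* 128, 333–391.

Hutchcroft, T. (2020). New critical exponent inequalities for percolation and the random cluster model. *Probab. Math. Phys.* 1.

Kesten, H. (1982). *Percolation Theory for Mathematicians*. Birkhäuser.

Kesten, H. and Zhang, Y. (1987). Strict inequalities for some critical exponents in two-dimensional percolation. *J. Stat. Phys.* 46, 1031–1055.

Kozma, G. and Nitzan, S. (2024). A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397.

Last, G., Penrose, M. D. and Zuyev, S. (2017). On the capacity functional of the infinite cluster of a Boolean model. *Ann. Appl. Probab.* 27, 1678–1701. Corrected version: arXiv:1601.04945.

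Leder, J. (2026). $\theta(p_c)=0$ for Bernoulli bond percolation on $\mathbb Z^d$ in all dimensions $d\ge2$. Lean 4 formalization produced by Claude under the direction of J. Leder.

[OA] Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher (2026). arXiv:2612.24674.

O'Donnell, R., Saks, M., Schramm, O. and Servedio, R. A. (2005). Every decision tree has an influential variable. *Proc. 46th IEEE FOCS*, 31–39.

Wang, J., Zhou, Z., Zhang, W., Garoni, T. M. and Deng, Y. (2013). Bond and site percolation in three dimensions. *Phys. Rev. E* 87, 052107.

Wu, W. and Yang, S. (2026). A new proof for $\theta(p_c)=0$. arXiv:2612.32129.
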